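\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{THEO}{Theorem}
\renewcommand{\theTHEO}{\Alph{THEO}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cF{\mathcal F}
\def\cA{\mathcal A}
\def\cM{\mathcal M}
\def\cC{\mathcal C}
\def\cT{{\mathbf c\Theta}}
\def\Gr{\mathrm{Gr}}
\def\Int{\operatorname{int}}
\def\supp{\operatorname{supp}}

\begin{document}

\title[Functions with constrained critical points]{Smooth functions with constrained critical points. Stable homotopy type and fundamental groups}
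\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold and Vassiliev determined the homology of spaces of functions that avoid a class of singularities, provided that the class occurs in codimension at least two. For polynomials in one variable, Katz, Shapiro and Welker replaced the class by an arbitrary set $\Theta$ of forbidden patterns.

We treat arbitrary patterns of degenerate critical points on manifolds of every dimension $n\ge2$, in the limit where cancelling pairs of critical points of all indices are added without bound. We prove that the space of functions avoiding $\Theta$ is weakly equivalent to the space of $1$-forms that are closed near their zeros and avoid $\Theta$.

This includes Morse functions, the case that the Arnold--Vassiliev theory leaves out. We show that Vassiliev's homological $h$-principle holds stably for them as well. On $\R^n$, their stable homology is that of $\Omega^n\Sigma^n$ of the disjoint union of the Grassmannians of $\R^n$. On a surface, every component of the stable space of Morse functions is a $K(\pi,1)$, and $\pi$ is a subgroup of a braid group.
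\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and outline of results}

Our starting point is the following three theorems, due respectively to V.~Arnold \cite{Ar}, to V.~Vassiliev \cite{Va}, and to G.~Katz, B.~Shapiro and V.~Welker \cite{KSW1}. Quoted results carry letters, and numbered results are proved here.

\begin{THEO}\label{A}
The space of smooth functions on $\R$ that equal $x$ for $|x|>1$ and have only quadratic and cubic critical points has fundamental group $\Z$.
\end{THEO}

\begin{THEO}\label{B}
Let $M$ be a compact $n$-manifold. Let $\mathfrak A$ be a closed semialgebraic class of $r$-jets of functions, invariant under changes of coordinates and of codimension at least $n+2$. Then the $r$-jet map, from the functions on $M$ that avoid $\mathfrak A$ to the continuous sections of the jet bundle that avoid $\mathfrak A$, is a homology equivalence.
\end{THEO}

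\begin{THEO}\label{C}
Let $\Theta$ be a closed set of patterns of real root multiplicities, of codimension at least two. The fundamental group of the space of real monic polynomials of degree $d$ that avoid $\Theta$ has an explicit finite presentation, and it stabilizes as $d$ grows in steps of two. If $\Theta$ consists of all patterns of codimension at least two, the space is homotopy equivalent to a wedge of $\lfloor (d-1)^2/4\rfloor$ circles.
\end{THEO}

After passing to primitives, Theorem \ref{C} is also a statement about critical points. Its homological counterpart is in \cite{KSW2}.

Theorems \ref{B} and \ref{C} extend Arnold's work in different directions. Theorem \ref{B} holds in every dimension, but it constrains one critical point at a time. It also excludes Morse functions, since degenerate critical jets have codimension $n+1$. Theorem \ref{C} allows conditions on the whole collection of critical points, but it uses a fact special to one variable: the functions with a given ordered pattern form a cell.

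In several variables, the functions with given critical points are subject to global obstructions, beginning with the Morse inequalities. In particular, Theorem \ref{B} is false for Morse functions; see \cite{CL}. The purpose of this paper is to show that all these obstructions are unstable. The stabilization consists in adding cancelling pairs of critical points, and it plays the role of the passage from $d$ to $d+2$ in Theorem \ref{C}.

\medskip\noindent\emph{Outline of the results:}
In \S\ref{sec:htpy} we prove the main result, Theorem \ref{main}. For every $n\ge2$ and every set $\Theta$ of patterns of degenerate critical points, the stable space of functions avoiding $\Theta$ is weakly equivalent to a space of $1$-forms. These forms are required to be closed only near their zeros. Thus the germs at the critical points and the direction of the gradient carry the entire stable homotopy type.

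In \S\ref{sec:hom} we prove Theorem \ref{homology}, the stable version of Theorem \ref{B} for Morse functions. Corollary \ref{disc} identifies the resulting homology on $\R^n$.

In \S\ref{sec:pi1} we turn to fundamental groups. On a surface, the stable space of Morse functions is aspherical, and a loop in it is contractible exactly when its critical points trace the trivial braid (Theorem \ref{surface}). On $\R^n$ with $n\ge4$, the fundamental group is an extension of an index two subgroup of a group of signed permutations by a group of order at most two (Theorem \ref{high}).

All these statements concern the limit. We give no bound on the number of cancelling pairs that a particular family requires.

\medskip
Homotopical versions of Theorem \ref{B} were obtained by Igusa \cite{Ig}, Eliashberg and Mishachev \cite{EM2}, and Kupers \cite{Ku}. In all of them birth--death points are permitted without restriction. Spaces of Morse functions on surfaces, with fixed numbers of critical points, were described by Kudryavtseva \cite{Kud}. To our knowledge, the stable homotopy type was not known for Morse functions or for general patterns.

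Section \ref{sec:htpy} rests on the wrinkling theorem of \cite{EM1}, and the idea of cutting a wrinkle into small pieces comes from there as well. Absorbing singularities into a supply of standard local models is in the spirit of \cite{El,Mu}. Section \ref{sec:hom} is an argument of group completion type, as in \cite{Mc,MS,Ku}.

\subsection{Zigzags, patterns and formal functions}\label{sec:setup}

Throughout, $n\ge2$. On $\R\times\R^{n-1}$ we use coordinates $(t,x)$, and we call $\{x=0\}$ the \emph{axis}. For $0\le i\le n-1$, put
\[
Q_i(x)=-x_1^2-\dots-x_i^2+x_{i+1}^2+\dots+x_{n-1}^2 .
\]
Fix a compactly supported radial function $\chi_0(x)$ that equals $1$ near $0$. Fix also a compactly supported $\beta_0(t)$ such that $1-\beta_0'$ has exactly two zeros, both simple, with $0$ between them. Rescaling $\beta_0$, we may assume that $|\beta_0(t)|\,|d\chi_0(x)|<|dQ_i(x)|=2|x|$ for $x\ne0$. For $\lambda>0$, let
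\[
w_\lambda(t,x)=-\lambda\,\beta_0(t/\lambda)\,\chi_0(x/\sqrt\lambda).
\]
The $x$-differential of $t+Q_i+w_\lambda$ vanishes only on the axis. Hence this function has exactly two critical points. They are nondegenerate, of indices $i$ and $i+1$.

\begin{definition}
A \emph{zigzag of index $i$} of a function is a closed coordinate box, centered at the origin and containing $\supp w_\lambda$ in its interior, on which the function equals $\mathrm{const}+t+Q_i+w_\lambda$. We \emph{shrink} it by decreasing $\lambda$, and \emph{erase} it by subtracting $w_\lambda$.

Let $W$ be a connected $n$-manifold without boundary. A Morse function $\varphi$ on $W$ is \emph{stabilized} if it has a sequence of disjoint zigzags that converges to an end of $W$ and in which every index occurs infinitely often.
\end{definition}

Zigzags can be created as follows. Let $\alpha$ be a $1$-form that is closed and nonzero near a point $p$. A \emph{chart} at $p$ is a germ of functions $x=(x_1,\dots,x_{n-1})$, vanishing at $p$, whose differentials form a coframe of $\ker\alpha_p$. Given $i$, it determines a further coordinate $t$ by $t(p)=0$ and $\alpha=d(t+Q_i(x))$. To \emph{insert} a zigzag at $p$ is to replace $\alpha$ by $\alpha+dw_\lambda$, with $\lambda$ small. In a compact family one can use a single $\lambda$. Charts with a given coframe form a convex set, and the reflection $x_1\mapsto-x_1$ does not affect the insertion.

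From now on we fix a stabilized $\varphi$ on $W$.

\begin{definition}
Let $f$ have isolated critical points and equal $\varphi$ outside a compact set. Its \emph{pattern} is the finite multiset of the types of its degenerate critical points, where germs are taken up to a change of coordinates and an additive constant. For any set $\Theta$ of patterns, $\cF^\cT$ is the space of such $f$ whose pattern is not in $\Theta$.

When $\Theta$ consists of all nonempty patterns, $\cF^\cT$ is the space $\cM$ of Morse functions equal to $\varphi$ outside a compact set.
\end{definition}

\begin{example}
Take a Morse function on a closed connected manifold $M$ and a regular point $p$. Insert zigzags of all indices accumulating at $p$, and let $W=M\setminus\{p\}$. Then $\cF^\cT$ is the direct limit of spaces of functions on $M$ that avoid $\Theta$ and are fixed near $p$, under the maps that add a zigzag near $p$.
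\end{example}

\begin{definition}
A \emph{formal function} is a $1$-form on $W$ that equals $d\varphi$ outside a compact set, has isolated zeros, and is closed near its zeros. Near each zero it has a primitive, so it has a pattern. The formal functions whose pattern is not in $\Theta$ form the space $\cA^\cT$. A formal function is \emph{holonomic} if it equals $df$, where $f=\varphi$ outside a compact set.
\end{definition}

A \emph{family} over a compact manifold $Z$ is smooth in $z\in Z$ and agrees with $\varphi$, or with $d\varphi$, outside one compact set. The symbol $d$ always denotes the differential along $W$. A family of formal functions must be closed on a neighborhood of its zero set in $Z\times W$. Homotopy groups are defined by means of families; that is, we use the simplicial set of families over simplices. If $\cF^\cT$ is open in $\varphi+C_c^\infty(W)$, as $\cM$ is, this gives its usual weak homotopy type.

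The following is the analog in $n$ variables of the problem posed in \cite{KSW1}.

\begin{problem}
Describe the homotopy type of $\cF^\cT$ in terms of the germs allowed by $\Theta$ and of the topology of $W$.
\end{problem}

\section{Computing the homotopy type of $\cF^\cT$}\label{sec:htpy}

In this section $Z$ is a closed disc of dimension $k\ge0$.

\subsection{Reduction to finitely many defects}

Let $g$ be a function on an open subset of $\R^k\times W$. A \emph{fibered wrinkle} of $g$ is given by coordinates $y$ on an open subset of $\R^k$ and fiber coordinates $(t,x)$, defined near the disc $\{x=0,\ t^2+|y|^2\le1\}$, in which
\[
g=\psi_y\big(t^3+3(|y|^2-1)t+Q_i(x)\big),\qquad \psi_y'>0 .
\]
The \emph{regularized differential} is obtained by adding to $dg$ a multiple of $dt$, supported near this disc, so that the $dt$-coefficient becomes positive on the axis. We use the fibered wrinkling theorem \cite[\S1.5]{EM1} for maps to $\R$.

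\begin{THEO}\label{D}
Let $X\subset\R^k\times W$ be open. Let $\alpha$ be a nowhere zero fiberwise $1$-form on $X$, and let $f$ be a function on $X$ with $\alpha=df$ outside a compact set. Then there is a function $g$, equal to $f$ outside a compact set, with finitely many disjoint fibered wrinkles and with $dg\neq0$ elsewhere. Moreover, $\alpha$ is joined to the regularized differential of $g$ by a compactly supported homotopy of nowhere zero fiberwise forms.
\end{THEO}

\begin{definition}
A family $\alpha$ of formal functions over $Z$ \emph{has $r$ defects} if $\alpha=dg$ outside $r$ disjoint boxes of the following kind, for some family $g$ of functions equal to $\varphi$ outside a compact set.

A box consists of an embedded closed $k$-disc $D\subset\Int Z$ and a smooth family of embeddings
\[
\iota_y\colon\Box=[-1,1]\times\{|x|\le\delta\}\longrightarrow W,\qquad y\in D,
\]
in whose coordinates
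\begin{equation}\label{defect}
g=v(y,t)+Q_i(x),\qquad \alpha=dg+\chi(x)\,m(y,t)\,dt,\qquad a:=\partial_tv+m>0 .
\end{equation}
Here $\chi$ takes values in $[0,1]$, equals $1$ near $0$, and is supported in $|x|<\delta/2$. The function $m\ge0$ is supported in the interior of $D\times[-1,1]$.
\end{definition}

Note that $\alpha$ has no zeros in a box. A family with no defects is holonomic.

\begin{lemma}\label{reduction}
A family of formal functions that is holonomic near $\partial Z$ is homotopic to one with finitely many defects. The homotopy creates no zeros and is stationary near $\partial Z$ and near the zero set.
\end{lemma}

\begin{proof}
Locally in $z$, choose primitives of $\alpha$ near its zeros and extend them to functions equal to $\varphi$ outside a compact set. Near $\partial Z$, take the given global primitive. A partition of unity on $Z$ yields a family $f$ with $df=\alpha$ near the zero set, near $\partial Z$, and outside a compact set. Apply Theorem \ref{D} to the complement of the zero set in $\Int Z\times W$.

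Consider one wrinkle, and write $c=t^3+3(|y|^2-1)t$. Then $\psi_y(c+Q_i)=\psi_y(c)+uQ_i$ for a smooth positive function $u$. Replacing $x$ by $\sqrt u\,x$ gives $g=v(y,t)+Q_i(x)$ near the disc of the wrinkle, with $\partial_tv\le0$ exactly on that disc. For small $\epsilon$ and $\delta$, restrict to
\[
|y|\le1+\epsilon,\qquad t^2\le(1+2\epsilon)^2-|y|^2,\qquad |x|\le\delta,
\]
and rescale $t$ by a function of $y$. This is a box, and $m$ can be chosen as in \eqref{defect}.

Both \eqref{defect} and the regularized differential differ from $dg$ by a multiple of $dt$, and both are positive along the axis. Off the axis, $dg$ is nonzero on the slices $t=\mathrm{const}$. So the linear homotopy between the two forms has no zeros.
\end{proof}

\subsection{Removing a defect}

The idea is to bring zigzags from infinity to the defect and to let them absorb it. These zigzags must avoid the other defects and all the zeros, which move, appear and disappear as $z$ varies. This may be impossible over the whole disc $D$, so we first cut the defect into small pieces.

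\begin{proposition}\label{remove}
A family with $r\ge1$ defects is homotopic to one with $r-1$ defects. The homotopy is holonomic near $\partial Z$. It is stationary near all zeros except those of finitely many zigzags of $\varphi$, which move but stay nondegenerate. No other zeros appear.
\end{proposition}

\begin{proof}
Fix one defect, with the notation of \eqref{defect}. Choose a compact $K\subset W$ whose interior contains all the boxes and the support of $g-\varphi$, and whose boundary contains no critical point of $\varphi$. Let $C\subset Z\times K$ be the union of the other boxes and of the zeros of $\alpha$ in $Z\times K$. This set is compact, and each fiber $C_z$ is a finite disjoint union of points and boxes.

Let $y_0\in D$. Remove from $W$ small disjoint closed balls around the components of $C_{y_0}$. Since $n\ge2$, the remaining open set $G$ is connected. It contains $W\setminus K$ and $\iota_{y_0}(\Box)$. For $y$ in some neighborhood $O$ of $y_0$ in $D$, the set $G$ misses $C_y$. After shrinking $O$, isotopy extension gives a smooth family of diffeomorphisms $\kappa_y$ of $W$, supported in $G\cap\Int K$, with
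\[
\kappa_y\circ\iota_{y_0}=\iota_y\qquad(y\in O).
\]
Fix a finite cover of $D$ by such neighborhoods $O$. Fix also $\eta>0$ with
\begin{equation}\label{eta}
\eta\,|d\chi|<|dQ_i|\quad\text{on }\supp d\chi .
\end{equation}

\smallskip\noindent\emph{Step 1: cutting the defect.}
Choose $\epsilon>0$ with $3\epsilon\max m<\eta$. By a partition of unity, write $m=m_1+\dots+m_s$, where $m_j\ge0$ is supported in the interior of a product $D_j\times J_j$. Here $J_j\subset(-1,1)$ is an interval of length at most $\epsilon$, and $D_j\subset\Int D$ is a closed ball lying in the interior of one of the sets $O$.

Choose pairwise disjoint closed intervals $I_j\subset J_j$, and functions $\beta_j(t)\ge0$ of integral $1$ supported in $\Int I_j$. Put
\[
A_j(y)=\int m_j(y,t)\,dt,\qquad e(y,t)=\sum_j\int_{-1}^t\big(m_j(y,t')-A_j(y)\beta_j(t')\big)\,dt' .
\]
The $j$-th summand of $e$ is supported in $D_j\times J_j$ and is bounded in absolute value by $A_j(y)$. Therefore
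\begin{equation}\label{small}
|e|\le2\epsilon\max m,\qquad 0\le A_j\le\epsilon\max m .
\end{equation}
By \eqref{eta}, the homotopy $\alpha+\tau e\,d\chi$, $0\le\tau\le1$, has no zeros in the box. It ends at a family $\alpha'$, which in the box equals
\begin{equation}\label{cut}
\alpha'=d(g+\chi e)+\chi\sum_jA_j\beta_j\,dt .
\end{equation}
The $j$-th term of the sum is supported over $D_j$, in the small box $\Box_j=I_j\times\{|x|\le\delta/2\}$. The boxes $\Box_j$ are pairwise disjoint. Choose $t_j\in\Int I_j$ and put $q_j=(t_j,0)$. Near the axis, $\alpha'=a\,dt+dQ_i$ is closed.

\smallskip\noindent\emph{Step 2: moving points.}
Choose disjoint zigzags $P_1,\dots,P_s$ of $\varphi$, of index $i$ and outside $K$, with centers $p_1,\dots,p_s$. Let $\alpha^0$ be $\alpha'$ with these zigzags erased.

Fix $j$, and let $y_0,O,G,\kappa_y$ be data as above with $D_j\subset\Int O$. Remove from $G$ the zeros of $\alpha^0$ outside $K$, which form a closed discrete set independent of $z$. Remove also the boxes $P_l$ and $\iota_{y_0}(\Box_l)$ for all $l\ne j$. What remains is open and connected. Hence it contains the support of a compactly supported isotopy $\theta_\tau$, with $\theta_0=\mathrm{id}$, such that
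\[
\theta_1(p_j)=\iota_{y_0}(q_j),\qquad\theta_1(P_j)\supset\iota_{y_0}(\Box_j).
\]
Let $\rho_j\colon Z\to[0,1]$ equal $1$ on $D_j$ and be supported in the interior of $O$. Define
\[
h^j_{z,\tau}=\kappa_z\circ\theta_{\tau\rho_j(z)}\circ\kappa_z^{-1}\quad(z\in O),\qquad h^j_{z,\tau}=\mathrm{id}\quad(z\notin O).
\]
This diffeomorphism fixes $C_z$ and all zeros of $\alpha^0_z$. For $l\neq j$ it also fixes $P_l$ and, when $z\in D$, the box $\iota_z(\Box_l)$ pointwise.

Now put
\[
h_{z,\tau}=h^1_{z,\tau}\circ\dots\circ h^s_{z,\tau},\qquad p_j(z,\tau)=h_{z,\tau}(p_j).
\]
The points $p_j(z,\tau)$ are distinct. They avoid the zeros of $\alpha^0_z$ and the other defects. They equal $p_j$ when $\tau=0$ and when $z$ is near $\partial Z$.

Let $y\in D_j$ and $\tau=1$. The factors with $l>j$ fix $P_j$, and those with $l<j$ fix $\iota_y(\Box_j)$. So $h_{y,1}(P_j)\supset\iota_y(\Box_j)$. As $h_{y,1}$ is injective, we obtain
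\begin{equation}\label{arrive}
p_j(y,1)=\iota_y(q_j),\qquad p_l(y,1)\notin\iota_y(\Box_j)\quad\text{for }l\ne j,\ y\in D_j .
\end{equation}

\smallskip\noindent\emph{Step 3: moving zigzags.}
The form $\alpha^0_z$ need not be closed near $p_j(z,\tau)$. To repair this, fix a Riemannian metric, and let $F$ be the function obtained by integrating $\alpha^0_z$ along the geodesics issuing from $p_j(z,\tau)$. Replace $\alpha^0_z$ by $\alpha^0_z+\zeta\,(dF-\alpha^0_z)$, where $\zeta$ is a cutoff on a small ball about this point. Since $dF=\alpha_z^0$ at the center, no zeros appear if the radius is small.

This replacement does nothing if $\alpha^0_z$ is closed on the ball. For a small radius, that is the case when $\tau=0$ and when $z$ is near $\partial Z$. By \eqref{cut} and \eqref{arrive}, it is also the case when $\tau=1$.

Next we choose charts at the points $p_j(z,\tau)$. For $\tau=0$ and near $\partial Z$, take the chart of $P_j$. Its coframe extends over $Z\times[0,1]$ by homotopy lifting. Since $D_j$ is a ball, we can deform the extension so that over $D_j\times\{1\}$ it is the coframe $dx$ of $\Box$, after reflecting the chart of $P_j$ if necessary. By convexity, there are charts with these coframes that equal the chart of $P_j$ where prescribed, and equal the coordinates $x$ of $\Box$ over $D_j\times\{1\}$.

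Starting from $\alpha'$, first shrink the zigzags $P_j$ to a common small size $\lambda$. Then let $\tau$ run from $0$ to $1$, inserting zigzags of index $i$ and size $\lambda$ at the points $p_j(z,\tau)$. This is a homotopy of formal functions. It is holonomic near $\partial Z$ and does not touch the other defects. Denote its end by $\alpha''$. Then $\alpha''-\alpha'$ is the differential of a family of compactly supported functions.

\smallskip\noindent\emph{Step 4: absorbing the pieces.}
Let $y\in D_j$. By \eqref{arrive} and compactness, for small $\lambda$ only the $j$-th zigzag meets $\iota_y(\Box_j)$, and it lies in the region where $\chi=1$. Its coordinates are $(T,x)$, with $T=\int_{t_j}^ta\,dt'$. So on the axis of $\Box_j$ the $dt$-coefficient of $\alpha''$ is
\[
a\cdot\big(1-\beta_0'(T/\lambda)\big).
\]
This is negative on a closed interval $\tilde I_j\subset\Int I_j$ around $t_j$, which we can choose independent of $y\in D_j$.

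Take $\tilde\beta_j\ge0$ of integral $1$ supported in $\tilde I_j$. Put $B_j(t)=\int_{-1}^t(\beta_j-\tilde\beta_j)$. Then $B_j$ is supported in $I_j$ and $|B_j|\le1$. Consider the homotopy
\[
\alpha''+\tau\sum_jA_j\big(B_j\,d\chi-\chi\tilde\beta_j\,dt\big),\qquad0\le\tau\le1 .
\]
It is supported in the boxes $\Box_j$ over $D_j$. Let us check that it does not change the zeros there.
\begin{itemize}
\item On $\supp d\chi$, the $x$-component is $dQ_i+(e+\tau A_jB_j)\,d\chi$. It is nonzero by \eqref{eta} and \eqref{small}.
\item At the remaining points off the axis, the $x$-component is unchanged, and it is nonzero by the choice of $w_\lambda$.
\item On the axis, the $dt$-coefficient changes only on $\tilde I_j$, where it was negative and decreases.
\end{itemize}
Thus the homotopy creates no zeros and is stationary near the existing ones. It ends at
\[
\alpha''+d\Big(\chi\sum_jA_jB_j\Big)-\chi\sum_jA_j\beta_j\,dt .
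\]
The last term cancels the sum in \eqref{cut}. Hence the final family is the differential of a family of functions outside the other $r-1$ boxes, and these functions equal $\varphi$ outside a compact set. Nothing has changed in those $r-1$ boxes.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $\varphi$ be a stabilized Morse function on a connected manifold $W$ of dimension $n\ge2$. For every set $\Theta$ of patterns, the map
\[
d\colon\cF^\cT\longrightarrow\cA^\cT
\]
is a weak homotopy equivalence.
\end{theorem}

\begin{proof}
Take a family in $\cA^\cT$ over a disc $Z$, holonomic near $\partial Z$. Apply Lemma \ref{reduction}, and then Proposition \ref{remove} once for each defect. Each application uses finitely many zigzags, so infinitely many of every index remain for the next one. We obtain a homotopy to a holonomic family, through families that are holonomic near $\partial Z$. No germ at a degenerate zero is changed, created or destroyed, so the homotopy stays in $\cA^\cT$. Hence all relative homotopy sets of $d$ are trivial.
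\end{proof}

\begin{remark}
Stabilization cannot be omitted. If $\varphi$ is a nonzero linear function on $\R^n$ with $n\ge3$, there is a formal function with exactly two zeros, nondegenerate of indices $0$ and $3$, because their Poincar\'e--Hopf indices cancel. The Morse inequalities forbid a function with these critical points that equals $\varphi$ outside a compact set.
\end{remark}

\section{The homology of the space of Morse functions}\label{sec:hom}

A \emph{Morse section} is a continuous section of the bundle of $2$-jets of functions that avoids the jets of degenerate critical points. Let $\Gamma$ be the space of Morse sections over $W$ that equal $j^2\varphi$ outside a compact set. We compare $\cM$ with $\Gamma$.

\subsection{Connected components}

Suppose that two Morse functions $f,g$ agree outside a compact set. Their \emph{count} $c(g,f)\in\Z^{n+1}$ records, index by index, the difference of their numbers of critical points in that set. Let $L\subset\Z^{n+1}$ be the lattice spanned by the vectors $\mathbf e_i+\mathbf e_{i+1}$, $0\le i<n$. A generic path from $f$ to $g$ has only finitely many births and deaths \cite{Ce}, so $c(g,f)\in L$.

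\begin{lemma}\label{components}
Let $U$ be a connected $n$-manifold. Let $f$ be a Morse function on $U$ with a locally finite family of disjoint zigzags, infinitely many of each index. Then $g\mapsto c(g,f)$ is a bijection from the set $\Pi$ of components of the space of Morse functions in $f+C_c^\infty(U)$ onto $L$.
\end{lemma}

\begin{proof}
The regular locus of a Morse function is connected, and its charts are connected up to reflection. So inserting a zigzag of index $i$ gives a well-defined map $\sigma_i\colon\Pi\to\Pi$. These maps commute.

Each $\sigma_i$ is onto, because every $g$ has a zigzag of index $i$ that can be erased. Suppose that $\sigma_i[g]=\sigma_i[g']$, and choose a path realizing this equality. Erase from the whole path a zigzag of index $i$ that lies outside all the supports involved. The ends of the new path are obtained from $g$ and $g'$ by erasing one zigzag and inserting another, so they represent $[g]$ and $[g']$. Thus $\sigma_i$ is bijective, and $\Z^n$ acts on $\Pi$.

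Next we show that a birth acts by some $\sigma_i$. This is a form of Cerf's uniqueness of births \cite{Ce}. At the moment of birth, the function $g_0$ equals $t^3+Q_i(x)$ plus a constant in a coordinate box. Fix a cutoff $\chi(x)$ equal to $1$ near $0$, and take $\epsilon$ small. If $e(t)$ is supported in $(-\epsilon,\epsilon)$ and $|e|\le2\epsilon^3$, then the critical points of $g_0+\chi e$ in the box lie on the axis and are those of the \emph{profile} $t^3+e$.

The two sides of the birth are represented by such functions $g_-$ and $g_+$, whose profiles have no and two critical points. Insert a small zigzag in $g_-$ on the axis, and deform its cutoff linearly into $\chi$. We get a second function of this form whose profile has two critical points. Consider the functions $[-\epsilon,\epsilon]\to[-\epsilon^3,\epsilon^3]$ that equal $t^3$ near the ends and have exactly two critical points, both nondegenerate. Any two of them are joined by a path of such functions. Hence $[g_+]=\sigma_i[g_-]$.

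It follows that the action of $\Z^n$ is transitive. Since $\sigma_i$ adds $\mathbf e_i+\mathbf e_{i+1}$ to the count, and these vectors are a basis of $L$, the lemma follows.
\end{proof}

\subsection{A criterion for a homology fibration}

We use the following result from \cite{MS}. Let $p\colon O\to B$ be a map to an open subset of a Euclidean space. Suppose that every point has arbitrarily small contractible neighborhoods $I$ such that $p^{-1}(b)\subset p^{-1}(I)$ is a homology equivalence for all $b\in I$. Then every fiber of $p$ maps to the homotopy fiber by a homology equivalence.

\begin{lemma}\label{fibration}
Let $B$ be open in a Euclidean space, let $Y$ be a space, and let $O\subset B\times Y$ be open, with slices $O_b\subset Y$. Suppose that, locally on $B$, there are isomorphisms $T_{b,b'}\colon H_*(O_b)\to H_*(O_{b'})$ such that
\begin{itemize}
\item[(i)] $T_{b',b''}T_{b,b'}=T_{b,b''}$;
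\item[(ii)] for each cycle $z$ in $O_b$, we have $T_{b,b'}[z]=[z]$ for all $b'$ sufficiently close to $b$.
\end{itemize}
Then $O_b$ maps to the homotopy fiber of $O\to B$ by a homology equivalence.
\end{lemma}

\begin{proof}
It suffices to show that $H_*(O_b)\cong H_*(O|_I)$ for a small closed cube $I$ and all $b\in I$. Write $I=I'\times J$ with $J$ an interval. By induction, each slice of $O|_I\subset J\times(I'\times Y)$ has the homology of a slice of $O$, and so these slices inherit (i) and (ii). Thus we may assume that $O\subset[0,1]\times Y$.

Use $T$ to identify all the groups $H_*(O_t)$ with one group $A$. By (ii), a cycle lying in $O_t$ for all $t$ in an interval has a constant class in $A$. Likewise, the map $A=H_*(O_t)\to H_*(O)$ is locally constant in $t$, hence independent of $t$. We show that it is bijective.

Let $c$ be a chain in $O$ whose boundary $z$ lies in the slice $O_0$. After subdivision, $c=c_1+\dots+c_r$, where $c_l$ lies in a product $J_l\times Y_l\subset O$. Here $J_1,\dots,J_r$ are intervals covering $[0,1]$, only consecutive ones overlap, and $0$ lies only in $J_1$. Put
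\[
z_l=\partial(c_1+\dots+c_l)-z .
\]
Then $z_0=-z$ and $z_r=0$. For $0<l<r$, the cycle $z_l$ lies in $(J_l\cap J_{l+1})\times(Y_l\cap Y_{l+1})$. Let $\bar z_l$ be its projection to $Y$. The cycles $\bar z_{l-1}$ and $\bar z_l$ are homologous in $Y_l$. So all the $\bar z_l$ have class zero in $A$. In particular $[z]=0$, which proves injectivity.

Now let $z=0$, and choose $s_l\in J_l$. Sliding each $c_l$ into the slice over $s_l$ shows that $c$ is homologous to a sum of chains in single slices and of products $\pm[s_l,s_{l+1}]\times\bar z_l$. The cycle $\bar z_l$ bounds in every slice over $[s_l,s_{l+1}]$. By compactness, we can cut this interval into pieces $J'$ such that $\bar z_l=\partial w$ with $J'\times w$ in $O$. Then $J'\times\bar z_l$ is homologous to $\pm\partial J'\times w$. So $c$ is homologous to a cycle lying in finitely many slices, which proves surjectivity.
\end{proof}

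\subsection{The stable Arnold--Vassiliev theorem}

We need Gromov's $h$-principle for open manifolds \cite[\S7.2]{EM3}, in the following special case.

\begin{THEO}\label{E}
Let $X$ be an open manifold, and let $A\subset X$ be a closed set such that every component of $X\setminus A$ contains a proper ray of $X$. Take a family of Morse sections over $X$, parametrized by a disc, which consists of $2$-jets of functions near $A$ and near the boundary of the disc. It can be deformed through Morse sections, relative to $A$ and to the boundary of the disc, into a family of $2$-jets of functions.
\end{THEO}

\begin{theorem}\label{homology}
Let $\varphi$ be a stabilized Morse function on a connected manifold $W$ of dimension $n\ge2$. Then $j^2\colon\cM\to\Gamma$ induces an isomorphism in integral homology.
\end{theorem}

\begin{proof}
Choose a properly embedded ray that misses the zigzags and converges to the same end as they do. Let $H$ be a thin closed tubular neighborhood of the ray, so that $H$ is a half-space, and put $N=W\setminus\Int H$. There is a decreasing sequence of such sets $H$ that eventually misses any compact set. So it suffices to prove the theorem for functions and sections that agree with $\varphi$ and $j^2\varphi$ on $H$.

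Let $E$ be the space of $f\in\varphi+C_c^\infty(W)$ that have no degenerate critical point in $N$. Let $B$ be the space of compactly supported perturbations of $\varphi|_H$ that have no degenerate critical point on $\partial H$. Let $E'$ and $B'$ be the spaces of Morse sections over $N$ and over $\partial H$ that equal $j^2\varphi$ outside a compact set.

The jet maps $E\to E'$ and $B\to B'$ are weak equivalences. To see this, apply Theorem \ref{E} to a thin open neighborhood $X$ of $N$ or of $\partial H$. For $A$, take the part of $X$ outside a large relatively compact open set that meets $X$ in a connected set and reaches the frontier of $X$. The resulting functions extend over $H$ by a cutoff.

The restriction $E'\to B'$ is a fibration, and its fiber is our space of sections. It remains to prove that the fiber of the restriction $E\to B$ maps to the homotopy fiber by a homology equivalence.

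Choose an affine extension $b\mapsto\tilde b$ from $H$ to $W$ that sends $\varphi|_H$ to $\varphi$. Let $Y=C_c^\infty(W\setminus H)$, and put
\[
O=\{(b,v)\in B\times Y:\ \tilde b+v\in E\}.
\]
We identify $(b,v)$ with the function $\tilde b+v$. The space $Y$ is dense among the compactly supported functions vanishing on $H$. A compact family in an open subset of a function space can be deformed linearly into a finite-dimensional affine subspace spanned by points of a given dense subspace. Hence we may replace $E$ and its fibers by $O$ and its slices, and we may work over finite-dimensional affine sections of $B$ and then pass to the limit. We verify the hypotheses of Lemma \ref{fibration} over such a section.

Every slice $O_b$ is nonempty, by general position. Fix $b_0$ and $v_0\in O_{b_0}$. For $b$ in a neighborhood of $b_0$, the function $f_b=\tilde b+v_0$ lies in $O_b$. Let $b$ and $b'$ be in this neighborhood.

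A cycle in $O_b$ consists of functions that equal $f_b$ outside one compact set $K\subset W\setminus H$. Let $U$ be the component of $W\setminus(K\cup H)$ adjacent to the connected hypersurface $\partial H$. The component of $W\setminus K$ containing $H$ is a neighborhood of the chosen end, and it stays connected when $H$ is removed. Therefore $U$ contains all but finitely many of the zigzags.

Call a function $u$, with compact support in $U\cup H$, a \emph{filler} from $b$ to $b'$ if
\[
u=\tilde b'-\tilde b\ \text{ near }H,\qquad f_b+u\in O_{b'},\qquad c(f_b+u,f_{b'})=0 .
\]
Here the count is taken on $W\setminus H$. The first two conditions are met by cutting off $\tilde b'-\tilde b$ and perturbing generically in $U$. The count then lies in $L$, and Lemma \ref{components}, applied to $U$, allows us to make it zero. So fillers exist. By the same lemma, any two are joined by a path of fillers.

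Adding a filler to all functions of the cycle gives a cycle in $O_{b'}$, since $\supp u$ misses $K$. Its homology class does not depend on the filler. A filler for a larger $K$ is also one for $K$, so the class depends only on the class of the original cycle. This defines $T_{b,b'}$.

The zero function is a filler from $b$ to $b$. Let $u$ be a filler from $b$ to $b'$. Let $u'$ be a filler from $b'$ to $b''$ for a compact set containing $K$ and the support of $f_b+u-f_{b'}$. Counts are additive, so $u+u'$ is a filler from $b$ to $b''$. This proves (i), and it shows that each $T_{b,b'}$ is invertible.

Finally, fix a cycle in $O_b$ and a cutoff $\zeta$ supported in $U\cup H$ and equal to $1$ near $H$. For $b'$ close to $b$, the function $\zeta\cdot(\tilde b'-\tilde b)$ is a filler. The linear homotopy from it to $\tilde b'-\tilde b$ is $C^2$-small, so it keeps the cycle in $O_{b'}$. This proves (ii).
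\end{proof}

Let $\Gr_i$ be the Grassmannian of $i$-planes in $\R^n$. Put $X_n=\Gr_0\sqcup\dots\sqcup\Gr_n$, with base point $\Gr_0$.

\begin{corollary}\label{disc}
For $W=\R^n$, we have $H_*(\cM;\Z)\cong H_*(\Omega^n\Sigma^nX_n;\Z)$. The first homology group of each component of $\cM$ is $\Z^4$ for $n=2$, and $(\Z/2)^{2n-1}$ for $n\ge3$.
\end{corollary}

\begin{proof}
The allowed $2$-jets at a point are those with nonzero differential or with nondegenerate Hessian. The nondegenerate quadratic forms retract onto $X_n$, by taking the negative eigenspace. So the allowed jets have the homotopy type of the join $S^{n-1}*X_n\simeq\Sigma^nX_n$, and $\Gamma\simeq\Omega^n\Sigma^nX_n$.

Each component of this loop space has first homology $\pi_{n+1}(\Sigma^nX_n)$. For $n=2$, this is $\pi_3(S^2\vee S^2\vee S^3)=\Z^4$. For $n\ge3$, it is the stable group
\[
\bigoplus_{i=1}^n\pi_1^s\big((\Gr_i)_+\big)=\bigoplus_{i=1}^n\big(\Z/2\oplus H_1(\Gr_i)\big),
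\]
and $H_1(\Gr_i)=\Z/2$ for $0<i<n$.
\end{proof}

\section{The fundamental group $\pi_1(\cM)$}\label{sec:pi1}

\subsection{Formal Morse functions and configuration spaces}

Let $M\subset W$ be a compact connected submanifold of codimension zero, with no critical point of $\varphi$ on its boundary. Let $\cA(M)$ be the space of formal functions that have nondegenerate zeros and equal $d\varphi$ near $W\setminus\Int M$. By Theorem \ref{main}, $\cM$ is weakly equivalent to the union of the spaces $\cA(M)$ over an exhaustion of $W$.

Let $\cC(M)$ be the space of finite subsets of $\Int M$ in which each point is labeled by a nondegenerate quadratic form on its tangent space. For such a configuration, let $M^\circ$ be $M$ with small open balls around its points removed.

\begin{lemma}\label{conf}
Recording the zeros and the Hessians gives a fibration $\cA(M)\to\cC(M)$. Its fiber is weakly equivalent to the space of sections of the cotangent sphere bundle of $M^\circ$ with prescribed values on $\partial M^\circ$.
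\end{lemma}

\begin{proof}
A homotopy of labeled configurations is induced by an ambient isotopy. This gives the lifting property. In a fiber, the local primitives differ from the given quadratic forms by terms of third order. Cutting these terms off on a small scale makes any compact family standard near the zeros, and it creates no new zeros. The only remaining condition is that the form does not vanish on $M^\circ$.
\end{proof}

\subsection{Surfaces}

By the \emph{braid group of $\varphi$} we mean the direct limit, over $M$, of the braid groups of $M$ based at the critical points of $\varphi$ in $M$.

\begin{theorem}\label{surface}
Let $n=2$. Every component of $\cM$ is a $K(\pi,1)$, and following the critical points embeds $\pi_1(\cM,\varphi)$ in the braid group of $\varphi$.

The image consists of the index-preserving braids that preserve the homotopy class of the nowhere zero form $d\varphi$ on the complement of the critical set. Here homotopies are stationary outside a compact subset of $W$, and they keep the form pointing outward near the minima and inward near the maxima.
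\end{theorem}

\begin{proof}
The definite forms of a given sign make up a convex set, and the indefinite ones are homotopy equivalent to a circle. So each component of $\cC(M)$ is, up to homotopy, a torus bundle over a colored configuration space of $M$, with one circle for each saddle. Since $\partial M\neq\emptyset$, it is aspherical.

The fiber in Lemma \ref{conf} is a space of sections of a circle bundle with fixed boundary values. Its components are contractible. They form a torsor under $H^1(M^\circ,\partial M^\circ)$, with integer coefficients twisted by the orientation. Therefore the components of $\cA(M)$ are aspherical, and $\pi_1(\cA(M),d\varphi)$ is the stabilizer of the class of $d\varphi$ in $\pi_1(\cC(M))$.

Rotating a saddle through the angle $\pi$ turns the form once on the surrounding circle. This adds the coboundary of that circle to its class. These coboundaries are linearly independent, again because $\partial M\ne\emptyset$. So the stabilizer meets the fundamental group of the torus trivially. It maps isomorphically onto the group of index-preserving braids that fix the class of $d\varphi$ modulo twists around the saddles. Now pass to the limit over $M$.
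\end{proof}

\subsection{Euclidean spaces of higher dimension}

Let $W=\R^n$ with $n\ge4$. A loop in $\cM$ permutes finitely many critical points of $\varphi$, preserving their indices. At a point of index $i$ with $0<i<n$, it may also reverse the orientation of the negative eigenspace. Let $\mathfrak S$ be the group of all such finitary signed permutations.

\begin{theorem}\label{high}
The monodromy homomorphism $\pi_1(\cM,\varphi)\to\mathfrak S$ has image of index two and kernel of order at most two. In particular, $\pi_1(\cM,\varphi)$ is locally finite.
\end{theorem}

\begin{proof}
Exhaust $\R^n$ by balls $M$. Their ordered configuration spaces are simply connected, and $\pi_1(\Gr_i)=\Z/2$ for $0<i<n$. Hence $\mathfrak S$ is the direct limit of the groups $\pi_1(\cC(M))$.

The cohomology of $(M^\circ,\partial M^\circ)$ is concentrated in degrees $1$ and $n$, and it is $\Z$ in degree $n$. The sphere $S^{n-1}$ is $2$-connected, and $\pi_n(S^{n-1})=\pi_{n+1}(S^{n-1})=\Z/2$. By obstruction theory, the fiber in Lemma \ref{conf} has at most two components, each with a fundamental group of order at most two. The exact sequence of the fibration bounds both the order of the kernel and the index of the image by two. These bounds persist in the limit.

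The abelianization of $\mathfrak S$ is $(\Z/2)^{2n}$. Indeed, there is a permutation sign for each of the $n+1$ indices, and a product of orientation signs for each of the $n-1$ intermediate ones. By Corollary \ref{disc}, the abelianization of $\pi_1(\cM,\varphi)$ is $(\Z/2)^{2n-1}$. So the monodromy is not surjective.
\end{proof}

\end{document}
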